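\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Kb}{\overline K}
\newcommand{\Berk}{\mathbf P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Df}{\mathfrak D}
\newcommand{\hh}{\widehat h}
\newcommand{\eps}{\varepsilon}

\title[Solvable points in backward orbits]{Solvable points in backward orbits of rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

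\begin{document}

\begin{abstract}
Let $\phi$ be a rational function of degree at least $2$ over a number field $K$. We prove that, unless $\phi$ is conjugate to a power map, a Chebyshev map or a CM Latt\`es map, every backward orbit of $\phi$ has only finitely many points in any solvable extension of $K$ of finite derived length. The case of abelian extensions is a recent theorem of Ferraguti and Pagano. We also prove that, for every $\phi$, the points of a backward orbit which generate Galois extensions of $K$ are all unramified outside one finite set of primes. Both results strengthen the finite ramification theorem of Ferraguti, Ostafe and Zannier.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field, let $\phi\in K(x)$ have degree $d\ge2$ and let $\alpha\in\PP^1(K)$. How simple can the Galois groups of the points of the backward orbit $\phi^{-\infty}(\alpha)=\bigcup_{n\ge0}\phi^{-n}(\alpha)$ be? To make this precise, put
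\[
K^{(0)}=K,\qquad K^{(\ell+1)}=(K^{(\ell)})^{\mathrm{ab}},
\]
so that $K^{(\ell)}$ is the largest Galois extension of $K$ whose group is solvable of derived length at most $\ell$. We ask when $\phi^{-\infty}(\alpha)$ has infinitely many points in $K^{(\ell)}$.

The case $\ell=1$ has been studied intensively since Andrews and Petsche \cite{AP} conjectured a classification of the abelian backward orbits of polynomials. Ferraguti, Ostafe and Zannier \cite[Theorem A]{FOZ} proved that the abelian points of $\phi^{-\infty}(\alpha)$ generate an extension of $K$ ramified at finitely many primes. They deduced that only post-critically finite maps can have an infinite abelian backward orbit. Leung and Petsche \cite{LP} added that the base point must then be preperiodic. The conjecture was settled in September 2026 in two independent papers. Ji, Song and Xie \cite{JSX} classified the virtually abelian backward orbits of polarized endomorphisms. Ferraguti and Pagano \cite{FP} proved that $\PP^1(K^{\mathrm{ab}})$ has only finitely many points of small canonical height, hence finitely many points of $\phi^{-\infty}(\alpha)$, unless $\phi$ is conjugate to a power, Chebyshev or CM Latt\`es map.

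Both proofs use that, in an abelian extension, a congruence between a number and one of its conjugates holds simultaneously at all primes above a given one. This is no longer true in $K^{(2)}$. Our main result answers the question for every $\ell$. As usual, $T_d$ is the Chebyshev polynomial of degree $d$, and $\alpha$ is \emph{exceptional} if its backward orbit is finite.

\begin{theoremA}\label{main}
Let $K$ be a number field, let $\phi\in K(x)$ have degree $d\ge2$ and let $\alpha\in\PP^1(K)$ be non-exceptional. The following are equivalent.
\begin{enumerate}
\item For some number field $L\supseteq K$ and some $\ell\ge1$, the set $\phi^{-\infty}(\alpha)\cap\PP^1(L^{(\ell)})$ is infinite.
\item For some number field $L\supseteq K$, we have $\phi^{-\infty}(\alpha)\subseteq\PP^1(L^{(2)})$.
\item The map $\phi$ is $\Kb$-conjugate to $x^{\pm d}$, to $\pm T_d$, or to a Latt\`es map of an elliptic curve with complex multiplication.
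\end{enumerate}
\end{theoremA}

Thus for all other maps the points of $\phi^{-\infty}(\alpha)$ lying in $K^{(\ell)}$ generate a \emph{finite} extension of $K$. No assumption is made on the critical orbits or the reduction of $\phi$, nor on the factorization of $\phi^n-\alpha$. In particular we do not use eventual stability, which serves in \cite{FOZ} to pass from infinitely many points to a whole backward orbit. The bound on the derived length cannot be dropped, because for $d\le4$ every backward orbit is solvable.

For example, take $\phi=x^2-c$ with $c\ne0,2$. Only finitely many of the numbers
\[
\pm\sqrt{c\pm\sqrt{c\pm\cdots\pm\sqrt{c+\alpha}}}
\]
can be rewritten with radicals nested to a given depth, even if roots of all orders are allowed.

The first step of the proof is a quantitative form of the theorem of Ferraguti, Ostafe and Zannier. In the remark following its proof, they explain why their argument does not extend to the points that generate a Galois extension of $K$. The next result covers these points too.

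\begin{theoremA}\label{ram}
Let $K$ be a number field, let $\phi\in K(x)$ have degree $d\ge2$ and let $\alpha\in\PP^1(K)$. There is a constant $C$ such that, for every $\beta\in\phi^{-\infty}(\alpha)$, an inertia subgroup of $G_K$ of residue characteristic $p$ moves a proportion at most $C/\log p$ of the $K$-conjugates of $\beta$. Consequently, the points $\beta\in\phi^{-\infty}(\alpha)$ with $K(\beta)/K$ Galois together generate an extension of $K$ ramified at finitely many primes.
\end{theoremA}

We outline the proof that (1) implies (3). Theorem \ref{ram} and class field theory give a place $v$ at which a solvable branch of the backward orbit is deeply ramified (Section \ref{s:ram}). An equidistribution estimate for the cosets of an abelian group (Section \ref{s:equi}) then shows that the $v$-adic Julia set avoids all small discs (Section \ref{s:julia}). This makes the points of the branch behave like uniformizers (Section \ref{s:local}). As a result, solvability passes from the Galois group of the branch to large normal subgroups of the geometric monodromy groups of the iterates of $\phi$. Such subgroups exist only for power, Chebyshev and Latt\`es maps (Section \ref{s:mon}), which are treated in Section \ref{s:end}.

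Several ideas are borrowed. The height argument for Theorem \ref{ram} refines the one in \cite{FOZ}. Playing equidistribution against local restrictions on conjugates goes back, in this subject, to Looper \cite{Lo}. Lemma \ref{det} combines Baker's determinant method \cite{Ba} with the variational proof of equidistribution of Fekete points (see \cite{BGM}). Lemma \ref{matroid} is a statement of Elekes--Szab\'o type (see \cite{BB}), proved with Lazarson's matroids \cite{La} and Ingleton's linearization by differentials \cite{In}. The discs in Proposition \ref{unif} are those of the geometric description of ramification groups \cite{AS}. The fixed point count in Proposition \ref{euclid} is in the spirit of \cite{GT}.

Theorem \ref{main} is not effective. Its proof uses the tree structure of a backward orbit, and does not give a height gap on the whole of $K^{(\ell)}$ like the one obtained in \cite{FP} for $\ell=1$.

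\subsection*{Notation}
We write $G_K$ for the absolute Galois group of $K$. Probabilities on $G_K$ refer to the Haar measure. The canonical height of $\phi$ is $\hh$. We call $\phi$ \emph{Euclidean} if it is $\Kb$-conjugate to $x^{\pm d}$, to $\pm T_d$ or to a Latt\`es map.

A finite place $v\mid p$ of $K$ comes with an embedding $\Kb\subseteq\C_v$, and $|p|=1/p$. We write $\|\cdot,\cdot\|$ for the chordal distance and $\Berk$ for the Berkovich projective line over $\C_v$. The canonical measure of $\phi$ on $\Berk$ is $\mu$, and its support is the Julia set $J$; see \cite{BR,Be}. For an extension $E'/E$ of local fields, $|\Df_{E'/E}|$ is the absolute value of a generator of the different.

\section{Galois points and finite ramification}\label{s:ram}

We first prove Theorem \ref{ram}, and then use it to find wild ramification in solvable branches.

\begin{proof}[Proof of Theorem \ref{ram}]
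Let $Z$ consist of $\alpha$ and the critical values of $\phi$. We may discard finitely many $p$, by increasing $C$. We may therefore replace $K$ by a finite extension $K'$: for almost all $p$ the inertia groups lie in $G_{K'}$, and a $K$-conjugacy class is a union of $K'$-conjugacy classes. So assume that $Z\cup\phi^{-1}(Z)\subseteq\PP^1(K)$.

Let $I$ be the inertia group of a prime $\mathfrak P\mid p$ of $\Kb$, and let $\equiv$ denote congruence modulo $\mathfrak P$. We may assume that $p$ is unramified in $K$, that $\phi$ has good and separable reduction, and that the critical values of the reduction are the reductions of those of $\phi$.

Let $x\in\phi^{-\infty}(\alpha)\setminus Z$ and $z\in Z$. The height of $x$ is bounded. By the product formula, the average of $-\log\|x',z\|_{\mathfrak P}$ over the conjugates $x'$ of $x$ is at most a constant $C_1$ independent of $x$ and $\mathfrak P$. If $I$ fixes $x'$ and $x'\equiv z$, then $\|x',z\|_{\mathfrak P}\le1/p$. Hence
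\begin{equation}\label{liouville}
\text{the proportion of $x'$ fixed by $I$ and congruent to $z$ is at most }C_1/\log p.
\end{equation}

Let $m\ge0$ be minimal with $\gamma=\phi^m(\beta)\in Z$. For a conjugate $x_m$ of $\beta$, put $x_j=\phi^{m-j}(x_m)$. For $1\le j\le m$, the point $x_j$ is uniformly distributed over the conjugates of a point of $\phi^{-\infty}(\alpha)\setminus Z$.

Suppose that $I$ moves $x_m$, and let $i$ be the largest index such that $I$ fixes $x_i$. Then $i\ge1$, and Hensel's lemma gives $x_i\equiv z$ for a critical value $z$. Let $i_z\le i$ be the least positive integer with $\phi^{i_z}(z)\equiv\gamma$. If $i>i_z$, then $\gamma$ is periodic modulo $\mathfrak P$, of exact period $q$ dividing $i-i_z$. In that case $x_{i-i_z}\equiv\gamma$, and so $x_q\equiv\gamma$.

Thus either $x_{i_z}$ is fixed by $I$ and congruent to $z$ for some $z$, or $x_q$ is fixed by $I$ and congruent to $\gamma$. The indices $i_z$ and $q$ do not depend on the conjugate. By \eqref{liouville}, the proportion of conjugates moved by $I$ is at most $(|Z|+1)C_1/\log p$.

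Finally, if $K(\beta)/K$ is Galois and ramified below $\mathfrak P$, then $I$ moves every conjugate of $\beta$. So $\log p\le C$.
\end{proof}

\begin{definition}
A \emph{solvable branch} is a sequence $\beta=(\beta_n)_{n\ge0}$ of distinct points of $\PP^1(K^{(\ell)})$, for some $\ell$, with $\beta_0=\alpha$ and $\phi(\beta_{n+1})=\beta_n$.
\end{definition}

From here to the end of Section \ref{s:mon} we fix a solvable branch. Let $X$ be its $G_K$-orbit, a profinite set, and let $\lambda$ be the invariant probability measure on $X$. By Northcott's theorem $X$ is infinite. Let $G$ be the group through which $G_K$ acts on $X$, with closed derived series $G=G_0\supseteq\dots\supseteq G_\ell=1$.

We will often use the following observation. In a $G_i$-orbit $O$, the $G_{i+1}$-orbits form a torsor under an abelian quotient of $G_i$. An element of $G$ that preserves $O$ acts on this torsor by an affine transformation.

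\begin{proposition}\label{wild}
There are a finite place $v$ and a constant $c_0>0$ such that, with $F=K_v$, each upper ramification group $G_F^u$ contains an element moving a subset of $X$ of measure at least $c_0$.
\end{proposition}

\begin{proof}
Let $i<\ell$ be maximal such that $G_i$ has finitely many orbits on $X$. Let $O$ be one of them. It is open, and its stabilizer is $G_{K'}$ for a number field $K'$. The torsor $O/G_{i+1}$ is infinite, so the action of $G_{K'}$ on it cuts out an infinite solvable extension $L/K'$.

The fixed set of a non-trivial affine transformation is empty or a coset of a proper closed subgroup. So an element of $G_{K'}$ that is non-trivial on $L$ moves a subset of $X$ of measure at least $c_0=\lambda(O)/2$. By Theorem \ref{ram}, applied to all the $\beta_n$, the extension $L/K'$ is ramified at finitely many primes.

Let $K''$ be the fixed field of the last term of finite index in the derived series of $\mathrm{Gal}(L/K')$. Then $L$ contains an infinite, finitely ramified abelian extension of $K''$. Ray class fields are finite, so this extension has unbounded conductor at some finite place of $K''$. Take for $v$ the place below it, with a compatible embedding.
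\end{proof}

We fix $v\mid p$ and $F$ from now on. The set $X^*$ of those $x=(x_n)\in X$ that are fixed by no $G_F^u$ is a decreasing intersection of sets of measure at least $c_0$. Hence $\lambda(X^*)>0$. For $x\in X^*$ the field $\bigcup_nF(x_n)$ has infinite conductor, that is, it is deeply ramified. By Coates and Greenberg \cite[\S2]{CG}, this implies
\begin{equation}\label{deep}
|\Df_{F(x_n)/F}|\to0,\qquad |\Df_{F'(x_n)/F(x_n)}|\to1\quad\text{for every finite }F'/F.
\end{equation}

\section{Equidistribution along cosets}\label{s:equi}

The aim of this section is Proposition \ref{cosets}. It needs an error term that can be summed over the levels of the branch, and it must hold for all subgroups of small index at once.

Call a subset of $(\PP^1)^s(\Kb)$ \emph{$m$-unisolvent} if it has $(m+1)^s$ elements and no non-zero form of multidegree $(m,\dots,m)$ vanishes on it.

\begin{lemma}\label{det}
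Let $f\colon\Berk\to\mathbb R$ be continuous with $\int f\,d\mu=0$, let $s\ge1$ and let $\eps>0$. There is a constant $C$ with the following property. Let $m\ge2$, and let $Z\subseteq(\PP^1)^s(\Kb)$ be $m$-unisolvent with all coordinates of canonical height at most $h$. Then the probability that $\tau\in G_K$ satisfies
\begin{equation}\label{bad}
\Bigl|\frac1{|Z|}\sum_{z\in Z}f(\tau z_1)\cdots f(\tau z_s)\Bigr|>\eps
\end{equation}
is at most $C(h+(\log m)/m)$.
\end{lemma}

\begin{proof}
We may assume that $m$ is large. Put $R=(m+1)^s$. A homogeneous lift $\Phi$ of $\phi$ defines a canonical metric $\|\cdot\|_w$ on $\OO(1)$ at each place $w$ of $K$, and hence on $\OO(m,\dots,m)$. Below, $C_w$ denotes constants independent of $m$ and $Z$, which vanish for almost all $w$.

The two coordinates of $\Phi^k$ have norm at most $e^{C_w}$, uniformly in $k$. They are coprime of degree $d^k$, so every binary form of degree $m\ge2d^k-1$ lies in the ideal they generate. The largest admissible $k$ has $d^k>m/(2d)$. By induction, the binary forms of degree $m$ are spanned by products of $O(\log m)$ such coordinates. Hence the forms of multidegree $(m,\dots,m)$ have a basis $S_1,\dots,S_R$ over $K$ with $\log\sup\|S_i\|_w\le C_w\log m$.

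Put $\Delta_w(\tau)=\log\|\det(S_i(\tau z))_{i\le R,\,z\in Z}\|_w$. Then $\Delta_w(\tau)\le C_wR\log m$. The determinant is non-zero, so the product formula gives
\[
\sum_w\frac{[K_w:\Q_w]}{[K:\Q]}\int\Delta_w(\tau)\,d\tau=-m\sum_{z\in Z}\sum_{j=1}^s\hh(z_j)\ge-smRh.
\]
Therefore the non-negative function $C_vR\log m-\Delta_v(\tau)$ has mean $O(mRh+R\log m)$. By Markov's inequality, it suffices to show that \eqref{bad} implies $\Delta_v(\tau)\le-cmR$ for a constant $c>0$.

Put $\tilde f(z)=f(z_1)\cdots f(z_s)$. Let $D_m(t)$ be the determinant norm of $S_1\wedge\dots\wedge S_R$ for the norm $S\mapsto\sup\|S\|_ve^{mt\tilde f}$. By \cite[Theorem A]{BGM}, the limit
\[
\vartheta(t)=\lim_{m\to\infty}\frac1{mR}\log\frac{D_m(t)}{D_m(0)}
\]
is differentiable at $0$, and $\vartheta'(0)$ is the integral of $\tilde f$ for the normalized Monge--Amp\`ere measure. That measure projects to $\mu^{\otimes s}$ \cite[\S2.8]{CL}, so $\vartheta'(0)=0$. The ultrametric Hadamard inequality gives
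\[
\Delta_v(\tau)+mt\sum_{z\in Z}\tilde f(\tau z)\le\log D_m(t)\le mR(\vartheta(t)+o(1)).
\]
Fix $t_0>0$ with $\vartheta(\pm t_0)<t_0\eps/2$. If \eqref{bad} holds, one of the choices $t=\pm t_0$ yields $\Delta_v(\tau)\le-mRt_0\eps/4$ for large $m$.
\end{proof}

The next lemma supplies unisolvent sets. It depends on the characteristic being zero.

\begin{lemma}\label{matroid}
Let $q$ be a prime and $r=2q+1$. There are $c,C>0$, depending only on $q$, with the following property. Let $A$ be an $\mathbb F_q$-vector space with $N$ elements, and let $a\mapsto x_a$ be an injection $A\to\C$. For $a\in A^r$ put $\Sigma a=a_1-a_2+\dots+a_r$. If $Q$ is a non-zero polynomial of degree at most $M$, then
\[
Q(x_{a_1},\dots,x_{a_r},x_{\Sigma a})=0
\]
holds for a proportion at most $CM^CN^{-c}$ of the $a\in A^r$.
\end{lemma}

\begin{proof}
At the cost of a factor $M$ we may assume that $Q$ is irreducible. Any $r$ of the indices $a_1,\dots,a_r,\Sigma a$ are independent and uniform. If $Q$ omits a variable, the proportion is therefore at most $M/N$. Otherwise $Q$ is coprime to each of its partial derivatives. Taking resultants in the last variable, we see that $Q$ and one of its partial derivatives both vanish for a proportion $O(M^2/N)$ only. It remains to bound the density $\delta$ of the set $S$ of those $a$ at which $Q$ vanishes and no partial derivative does.

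Apply the Cauchy--Schwarz inequality $r$ times. For a proportion at least $\delta^{2^r}$ of the pairs $(a,b)$, the whole box $\prod_i\{a_i,b_i\}$ lies in $S$. Fix $b$ so that this holds for all $a$ in a set $T$ with $|T|\ge\delta^{2^r}N^r$. Let $a^{(i)}$ be $a$ with $a_i$ replaced by $b_i$. In the variables $e_1,\dots,e_r,s,t_1,\dots,t_r$, let $W$ be defined by
\[
Q(e_1,\dots,e_r,s)=0,\qquad Q(e_1,\dots,e_{i-1},x_{b_i},e_{i+1},\dots,e_r,t_i)=0\quad(1\le i\le r).
\]
Each $a\in T$ gives a different point $P_a\in W$, with $e_i=x_{a_i}$, $s=x_{\Sigma a}$ and $t_i=x_{\Sigma a^{(i)}}$. At $P_a$ the scheme $W$ is smooth, the $de_j$ form a basis of the cotangent space, and
\[
ds=\sum_j\nu_j\,de_j,\qquad dt_i=\sum_{j\ne i}\nu_{ij}\,de_j,
\]
with all coefficients non-zero.

Suppose that every triple $ds,de_i,dt_i$ is dependent. Then $dt_i$ is a non-zero multiple of $ds-\nu_i\,de_i$. As $r-1\ne0$ in $\C$, the $dt_i$ then form a basis. So in any case one of the following is a system of local coordinates at $P_a$: either $(t_1,\dots,t_r)$, or some triple $(s,e_i,t_i)$ completed by $r-3$ of the $e_j$.

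Each of these systems takes at most $N^{r-1}$ values as $a$ varies, because in $A$ we have
\[
\sum_i\Sigma a^{(i)}=(r-1)\Sigma a+\Sigma b=\Sigma b,\qquad \Sigma a-\Sigma a^{(i)}=\pm(a_i-b_i).
\]
By B\'ezout's theorem, each fibre of such a system on $W$ has at most $M^{r+1}$ isolated points. Hence $\delta^{2^r}N^r\le|T|=O(M^{r+1}N^{r-1})$.
\end{proof}

\begin{proposition}\label{cosets}
Let $V\subseteq\Berk$ be an open set meeting $J$. There are $\theta,c,C>0$ with the following property. Let $A$ be an abelian group of order $N$, and let $a\mapsto x_a$ be an injection $A\to\PP^1(\Kb)$ with $\hh(x_a)\le h$. For $\tau\in G_K$ outside a set of probability at most $C(h+N^{-c})$, every coset of every subgroup of $A$ of index at most $d$ contains at least $\theta N$ elements $a$ with $\tau x_a\in V$.
\end{proposition}

\begin{proof}
We may assume that $N$ is large. Choose a continuous $f_0$ with $0\le f_0\le1_V$ and $\int f_0\,d\mu=2d\theta>0$. Put $f=f_0-2d\theta$, $f_\tau(a)=f(\tau x_a)$ and $e=d!$. It suffices to bound by $\theta$ the normalized Fourier coefficients of $f_\tau$ at the characters of $A/eA$. Indeed, $f_0(\tau x_a)$ then has mean at least $d\theta$ on each coset in the statement.

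We define a subgroup $B$ with $|B|\ge N^{c_1}$, where $c_1>0$ depends only on $d$. If $|eA|\ge\sqrt N$, let $B=eA$. Otherwise $|A[e]|\ge\sqrt N$, and we take $B=A[q]$ for a suitable prime $q\le d$. Call a coset of $B$ \emph{good} for $\tau$ if the Fourier coefficients of $f_\tau$ on that coset, at the restrictions of the characters of $A/eA$, are bounded by $\theta/2$. Since $|f|\le1$, we are done if the proportion of cosets that are not good is at most $\theta/2$. By Markov's inequality, it suffices to show that a given coset fails to be good with probability $O(h+|B|^{-c})$ for some $c>0$. After a translation, this coset is $B$.

If $B=eA$, only the trivial character occurs. Lemma \ref{det} applies with $s=1$ and $m=|B|-1$.

If $B=A[q]$, put $r=2q+1$. Then
\begin{equation}\label{fourier}
\sum_{\chi\in\widehat B}|\widehat{f_\tau}(\chi)|^{r+1}=\frac1{|B|^r}\sum_{a\in B^r}f_\tau(a_1)\cdots f_\tau(a_r)f_\tau(\Sigma a).
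\end{equation}
Let $m=\lfloor|B|^{c_2}\rfloor$ with $c_2>0$ small. From the set of tuples $(x_{a_1},\dots,x_{a_r},x_{\Sigma a})$, remove disjoint $m$-unisolvent subsets for as long as possible. A non-zero form of multidegree $(m,\dots,m)$ vanishes on what remains. By Lemma \ref{matroid}, applied in a coordinate where no $x_a$ is infinite, the remainder has proportion $o(1)$. Apply Lemma \ref{det} to each removed subset, and then Markov's inequality. We find that \eqref{fourier} is at most $(\theta/2)^{r+1}$ outside a set of probability $O(h+(\log m)/m)$.
\end{proof}

\section{The Julia set at the wild place}\label{s:julia}

We now show that the solvable branch imposes a strong restriction on $J$.

\begin{proposition}\label{nosplit}
Let $V\subseteq\Berk$ be open, and let $G'\subseteq G_F$ be an open subgroup. Suppose that whenever $\sigma\in G'$ fixes a point $z\in V\cap\PP^1(\Kb)$, it fixes every point of $\phi^{-1}(z)$. Then $V\cap J=\varnothing$.
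\end{proposition}

\begin{proof}
Suppose that $V$ meets $J$, and take $\theta,c,C$ from Proposition \ref{cosets}.

Fix $i<\ell$. For a $G_i$-orbit $O\subseteq X$, let $O_n=\{x_n:x\in O\}$ and let $A_n(O)$ be the torsor of $G_{i+1}$-orbits in $O_n$. Its cardinality $N_n$ does not depend on $O$. If $a'\in A_n(O)$ lies over $a\in A_{n-1}(O)$, then $a'$ contains a preimage of each point of $a$. So $N_n/N_{n-1}$ is an integer at most $d$.

Call $O_n$ \emph{thin} if there is a coset of index at most $d$ in $A_n(O)$ whose members together contain fewer than $\theta|O_n|/2$ points of $V$. Partition $O_n$ into transversals for the $G_{i+1}$-orbits. If $\tau O_n$ is thin, then the conclusion of Proposition \ref{cosets} fails for at least half of these transversals. This has probability at most $2C(d^{-n}\hh(\alpha)+N_n^{-c})$.

Let $Y_i(n_0)$ be the union of the orbits $O$ for which $O_{n-1}$ is thin for some $n>n_0$ with $N_n>N_{n-1}$. At each such $n$ the number $N_n$ at least doubles. The above bounds are therefore summable over these $n$, and
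\[
\lambda(Y_i(n_0))\to0\qquad\text{as }n_0\to\infty.
\]

Now let $\sigma\in G'$ fix all conjugates of $\beta_{n_0}$. Let $P_i$ be the set of $x\in X$ such that, for some $n$, the element $\sigma$ preserves $G_ix_n$ and moves $x_n$. Then $P_\ell=\varnothing$, and $P_0$ is the set of points moved by $\sigma$. We claim that
\begin{equation}\label{induct}
\lambda(P_i)\le(1+2/\theta)\,\lambda(P_{i+1})+\lambda(Y_i(n_0)).
\end{equation}

Let $O$ be a $G_i$-orbit that meets $P_i\setminus P_{i+1}$. There is an $n$ such that $\sigma$ preserves $O_n$ and acts non-trivially on $A_n(O)$. Take the least one. Then $n>n_0$, the action on $A_{n-1}(O)$ is trivial, and $N_n>N_{n-1}$. The map $a'\mapsto\sigma a'-a'$ on $A_n(O)$ is affine, is not identically zero, and has values in a group of order at most $d$. One of its non-zero fibres projects to a coset $S\subseteq A_{n-1}(O)$ of index at most $d$. Every $a\in S$ has a lift moved by $\sigma$.

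Suppose that $x\in O$ and $x_{n-1}\in a\cap V$ with $a\in S$. If $\sigma$ fixed $x_{n-1}$, it would fix all its preimages, hence all lifts of $a$. So $\sigma$ moves $x_{n-1}$ while preserving $a$, and $x\in P_{i+1}$. Thus either $O\subseteq Y_i(n_0)$, or $P_{i+1}$ has measure at least $\theta/2$ for the $G_i$-invariant probability on $O$. Integrating over the orbits proves \eqref{induct}.

By \eqref{induct}, for large $n_0$ all these $\sigma$ satisfy $\lambda(P_0)<c_0$. They form an open subgroup of $G_F$, which contains $G_F^u$ for large $u$. This contradicts Proposition \ref{wild}.
\end{proof}

\begin{corollary}\label{nodiscs}
There is $\rho\in(0,1)$ such that no open Berkovich disc of chordal radius $\rho$ meets $J$. All iterates of $\phi$ are $\rho^{-2}$-Lipschitz on $\PP^1(\C_v)$.
\end{corollary}

\begin{proof}
Call an open disc \emph{split} if its preimage is a disjoint union of $d$ discs, each mapped bijectively onto it. These $d$ discs are preserved by an open subgroup of $G_F$. By Proposition \ref{nosplit}, split discs do not meet $J$.

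By the inverse function theorem, for each $\rho'>0$ there is $\rho\le\rho'$ such that every disc of radius $\rho$ at distance at least $\rho'$ from the critical values is split. So every classical point of $J$ is a critical value. Such a point would have finite backward orbit, but exceptional points do not lie in $J$. Hence $J$ has no classical points. It is closed, so it avoids the discs of some radius $\rho'$ about the critical values. The first assertion follows.

If $D$ is an open disc of radius $\rho$, then $\phi^k(D)$ is an open disc avoiding $J$. Its complement is a closed disc meeting $J$, and so contains an open disc of radius $\rho$. Move the centre of the latter to $\infty$ by an isometry. Then $|\phi^k|\le\rho^{-1}$ on $D$, and the Schwarz lemma gives the Lipschitz bound on $D$. For points at distance at least $\rho$ the bound is trivial.
\end{proof}

In particular $\infty\notin J$. After conjugating by $x\mapsto p^jx$ we assume from now on that $J\subseteq\{|x|<1\}$, and we take $\rho$ for this coordinate.

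\section{Local fields along a branch}\label{s:local}

In this section we fix $x=(x_n)\in X^*$. We put $\kappa_k=\min_{\xi\in J}|(\phi^k)'|_\xi$.

\begin{lemma}\label{fatou}
All accumulation points of $(x_n)$ in $\Berk$ lie in $J$. Moreover, there are $n_0$ and $c>0$ such that $|(\phi^{n-m})'(x_n)|\ge c\,\kappa_{n-m}$ for all $n>m\ge n_0$.
\end{lemma}

\begin{proof}
Suppose that a component $\Omega$ of $\Berk\setminus J$ contains infinitely many $x_n$. Then $\Omega$ is periodic, of period $q$ say, and these $n$ form a residue class modulo $q$. If $\phi^q$ were injective on $\Omega$, we would have $F(x_{n+q})=F(x_n)$ for these $n$, contrary to \eqref{deep}. By Rivera-Letelier's classification of periodic components \cite[Chapter 9]{Be}, $\Omega$ is therefore the immediate basin of an attracting fixed point $a$ of $\phi^q$, and $\phi^q$ has degree at least $2$ on it. The iterates of $\phi^q$ tend to $a$ uniformly on compact subsets of $\Omega$. Since the $x_n$ are distinct, they leave every such subset. This proves the first assertion.

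For classical $z$, let $g(\cdot,z)$ be the Green function of $J$ with pole at $z$ \cite[Chapter 7]{BR}. It is positive on the component of $z$, harmonic there away from $z$, and zero elsewhere. It is continuous at the points of $J$, because none of them is classical. We claim that
\begin{equation}\label{green}
\sum_{n\text{ large}}g(x_n,z)<\infty.
\end{equation}
This is clear unless $z$ lies in a component $\Omega$ as above. In that case let $a'\in\Omega$ be a second preimage of $a$ under $\phi^q$, counting multiplicities. By the maximum principle, $g(\cdot,z)$, $g(\cdot,a)$ and $g(\cdot,a')$ are comparable outside a compact subset of $\Omega$. The pullback formula for Green functions gives a $c'>0$ such that, for large $n$,
\[
g(x_n,a)\ge g(x_{n+q},a)+g(x_{n+q},a')\ge(1+c')\,g(x_{n+q},a).
\]
This proves \eqref{green}.

Put $u=\log|\phi'|+\sum_zg(\cdot,z)$, where $z$ runs over the zeros of $\phi'$ in $\PP^1$ with multiplicity. The function $\sum_{j<k}u\circ\phi^j$ is superharmonic off $J$. It is continuous at the points of $J$, where it equals $\log|(\phi^k)'|$. So it is at least $\log\kappa_k$ everywhere. Evaluate it at $x_n$ with $k=n-m$, and use \eqref{green}.
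\end{proof}

Let $\breve F$ be the completion of the maximal unramified extension of $F$. For each finite extension $E/\breve F$ fix a uniformizer $\pi_E$, with minimal polynomial $f_E$ over $\breve F$. Each $z\in\OO_E$ is uniquely of the form $g(\pi_E)$, with $g\in\OO_{\breve F}[T]$ of degree less than $[E:\breve F]$. Put $\partial_Ez=g'(\pi_E)$. The non-zero terms of $g(\pi_E)$ have distinct absolute values, and so have those of $g'(\pi_E)$. Hence
\begin{equation}\label{der}
|\partial_Ez|\le p|z|,\qquad |g^{(i)}(\pi_E)|\le p|\partial_Ez|\quad(i\ge1).
\end{equation}

If $[E':E]=e$, we can write $\pi_E=P(\pi_{E'})$ with $P=T^e\epsilon(T)$, where $\epsilon\in\OO_{\breve F}[T]$ and $\epsilon(0)$ is a unit. By Weierstrass preparation, $P-\pi_E$ is the minimal polynomial of $\pi_{E'}$ over $E$ times a unit of $\OO_E[[T]]$. Therefore
\begin{equation}\label{trans}
|P'(\pi_{E'})|=|\Df_{E'/E}|,\qquad |f_E(P(T))|=|f_{E'}(T)|\quad\text{for }|T|<1.
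\end{equation}

Put $E_n=\breve F(x_n)$. By Lemma \ref{fatou}, $|x_n|<1$ for large $n$.

\begin{proposition}\label{unif}
We have $\liminf_n|\partial_{E_n}x_n|>0$, and $\kappa_k\to0$ as $k\to\infty$.
\end{proposition}

\begin{proof}
By Lemma \ref{fatou}, the $x_n$ eventually stay away from the critical points. After increasing $n_0$, there is thus $c\in(0,1)$ such that, for $n\ge n_0$, we have $|x_n|<1$ and $x_n$ is at distance at least $c$ from all other preimages of $x_{n-1}$. For these $n$ write $\pi_n=\pi_{E_n}$, $f_n=f_{E_n}$, $x_n=g_n(\pi_n)$ and $\pi_n=P_n(\pi_{n+1})$ as above.

Write $\phi=A/B$ with $A,B\in\OO_F[T]$ coprime, and let $R\ne0$ be the resultant of the associated forms of degree $d$. Take $\delta\in|\C_v^\times|$ with $\delta<c\rho^2|R|$. Let $U_n$ be the closed disc about $\pi_n$ on which $\sup|f_n|=\delta$. Its radius is less than $1$, and $P_n(U_{n+1})=U_n$ by \eqref{trans}. We take $\delta$ so small that $U_{n_0}$ contains only one root of $f_{n_0}$.

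If $U_n$ contains only one root of $f_n$, then $|f_n'(\pi_n)|>\delta$. By \eqref{deep}, there is therefore a least $m>n_0$ such that $U_m$ contains a root $\tilde\pi\ne\pi_m$ of $f_m$. By minimality $P_{m-1}(\tilde\pi)=\pi_{m-1}$. So $g_m(\tilde\pi)$ is a preimage of $x_{m-1}$ different from $x_m$, and the disc $g_m(U_m)$ has radius at least $c$.

The integral polynomial $A(g_{j+1})-(g_j\circ P_j)B(g_{j+1})$ vanishes at $\pi_{j+1}$, so it is divisible by $f_{j+1}$. Hence $\|\phi\circ g_{j+1},g_j\circ P_j\|\le\delta/|R|$ on $U_{j+1}$. For $n>m$ put $Q=P_m\circ\dots\circ P_{n-1}$. Corollary \ref{nodiscs} and the ultrametric inequality give
\[
\|\phi^{n-m}\circ g_n,\ g_m\circ Q\|\le\rho^{-2}\delta/|R|<c\qquad\text{on }U_n.
\]
So $\phi^{n-m}\circ g_n$ has no pole on $U_n$, and it maps $U_n$ onto $g_m(U_m)$ with the same degree as $g_m\circ Q$. The disc $D_n=g_n(U_n)$ thus has radius at least $c\rho^2$, and
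\[
\deg(g_n|_{U_n})\deg(\phi^{n-m}|_{D_n})=\deg(g_m|_{U_m})\deg(Q|_{U_n}).
\]

The zeros of $Q-\pi_m$ in $U_n$ are simple and are conjugates of $\pi_n$ over $E_m$. Their images under $g_n$ are distinct points of $D_n\cap\phi^{-(n-m)}(x_m)$. So $\deg(Q|_{U_n})\le\deg(\phi^{n-m}|_{D_n})$, and
\[
\deg(g_n|_{U_n})\le N:=\deg(g_m|_{U_m}).
\]
Hence $|g_n^{(i)}(\pi_n)/i!|\ge c\rho^2$ for some $1\le i\le N$. By \eqref{der}, $|\partial_{E_n}x_n|\ge c\rho^2|N!|/p$. This is the first assertion.

The quotient $(\phi^{n-m}\circ g_n-x_m)/(Q-\pi_m)$ is analytic on $U_n$. It is bounded there by the inverse of the radius of $U_m$, since the supremum norm is multiplicative. Evaluating it at $\pi_n$ gives
\[
|(\phi^{n-m})'(x_n)|\,|\partial_{E_n}x_n|=O(|Q'(\pi_n)|)=O(|\Df_{E_n/E_m}|).
\]
By \eqref{deep} and the first assertion, $(\phi^{n-m})'(x_n)\to0$. Lemma \ref{fatou} now gives $\kappa_k\to0$.
\end{proof}

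\section{Solvable normal subgroups of monodromy groups}\label{s:mon}

Let $\Gamma_k$ be the Galois group of $\phi^k(y)=t$ over $\Kb(t)$, acting on the $d^k$ roots. In this section we transfer solvability from the branch to $\Gamma_k$, and conclude that $\phi$ is Euclidean.

\begin{proposition}\label{normal}
There is $\rho_1>0$ such that each $\Gamma_k$ has a normal subgroup of derived length at most $\ell$ whose orbits have at least $\rho_1/\kappa_k$ elements.
\end{proposition}

\begin{proof}
By Proposition \ref{unif}, there are $c_1>0$ and a set $X_0\subseteq X^*$ of positive measure on which $\liminf_n|\partial_{E_n}x_n|>c_1$. These do not depend on $k$. Put $C=p/c_1$.

Fix $k$ and write $\Gamma=\Gamma_k$. Let $M$ be the splitting field, $y\in M$ a root, and $\mathcal C$ the smooth projective curve with function field $M$. Let $\mathcal J=t^{-1}(J)=y^{-1}(J)$, inside the analytification of $\mathcal C$ over $\C_v$. It is compact, $\Gamma$-invariant and has no classical points.

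\emph{Step 1: a subgroup $H$.} Let $\eps>0$. The orbits of the open normal subgroups of $G_K$ generate the topology of $X$. So there are a number field $K_\eps$ and a $G_{K_\eps}$-orbit in $X$ in which $X_0$ has relative measure greater than $1-\eps$. We may choose $K_\eps$ so large that $\mathcal C$, $t$, $y$ and the elements of $\Gamma$ are defined over it. Take $x$ in this orbit, and $P_n\in\mathcal C(\Kb)$ with $y(P_n)=x_{n+k}$, so that $t(P_n)=x_n$.

For large $n$, the rule $\sigma P_n=\gamma_\sigma^{-1}P_n$ defines a homomorphism from $G_{K_\eps(x_n)}$ onto a subgroup $H_n$ of $\Gamma$. Since $x_{n+k}\in\PP^1(K^{(\ell)})$, every $\gamma$ in the $\ell$-th derived subgroup of $H_n$ satisfies $y(\gamma P_n)=y(P_n)$. For large $n$ this forces $\gamma$ to fix $y$.

The group $\Gamma$ has finitely many subgroups. So there is one $H$ such that, for a sequence of $\eps$ tending to $0$, we have $H_n=H$ for infinitely many $n$. We consider only these $\eps$ and $n$.

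\emph{Step 2: we show that}
\begin{equation}\label{opnorm}
|db/dt|_\eta\le C|b|_\eta\qquad\text{for all }b\in M^H\text{ and }\eta\in\mathcal J.
\end{equation}
We may assume that $b$ is non-constant and that $|b|<1$ on $\mathcal J$. Let $R(t,b)=0$ be an irreducible relation whose coefficients are algebraic integers. Write $R_1,R_2\in M$ for the two partial derivatives of $R$ at $(t,b)$, so that $db/dt=-R_1/R_2$. For $\delta>0$ consider the open set
\[
W_\delta=\bigl\{\,|t|<1,\ |b|<1,\ |R_1|>\max(C|bR_2|,\delta)\,\bigr\}.
\]

Let $F'/F$ be a finite extension that contains $K_\eps$ and over which $b$ and $R$ are defined. Take $\tau\in G_{K_\eps}$ with $\tau x\in X_0$, and suppose that $\tau P_n\in W_\delta$. Put $E=\breve F(\tau x_n)$, $E'=F'E$ and $\pi=\pi_{E'}$. Since $b$ is $H$-invariant, $b(\tau P_n)\in\OO_{E'}$.

By \eqref{der}, we have $b(\tau P_n)=h(\pi)$ for an integral polynomial $h$ with $|h'(\pi)|\le p|b(\tau P_n)|$. By \eqref{trans}, we have $\tau x_n=g(\pi)$ for an integral polynomial $g$ with
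\[
|g'(\pi)|=|\partial_E(\tau x_n)|\,|\Df_{E'/E}|.
\]
This exceeds $c_1$ for large $n$, by \eqref{deep}. The polynomial $R(g,h)$ is divisible by the minimal polynomial of $\pi$ over $F'\breve F$. Differentiating gives
\[
|R_1(\tau P_n)g'(\pi)+R_2(\tau P_n)h'(\pi)|\le|\Df_{E'/F'\breve F}|.
\]
The right side tends to $0$ by \eqref{deep}. For large $n$ this contradicts $\tau P_n\in W_\delta$.

Thus the proportion of $K_\eps$-conjugates of $P_n$ lying in $W_\delta$ has upper limit at most $\eps$. The $P_n$ are distinct and $\hh(t(P_n))\to0$. By the equidistribution theorem \cite{CL,Yu}, their conjugates equidistribute to the normalized pullback $t^*\mu$, whose support is $\mathcal J$. So $W_\delta$ has measure at most $\eps$. Letting $\eps\to0$ shows that $W_\delta\cap\mathcal J=\varnothing$. As $\delta$ is arbitrary, \eqref{opnorm} follows.

\emph{Step 3: the normal subgroup.} Let $N$ be the intersection of the conjugates of $H$. Its $\ell$-th derived subgroup is normal in $\Gamma$ and fixes $y$, so it is trivial. By L\"uroth's theorem, $\Kb(y)\cap M^N=\Kb(B(y))$ for a rational function $B$. The degree of $B$ is the size of the $N$-orbits.

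Choose $\eta\in\mathcal J$ with $|(\phi^k)'(y)|_\eta=\kappa_k$. Let $\Omega$ be a complete algebraically closed extension of the residue field of $\eta$, and let $t_0,y_0\in\Omega$ be the values of $t,y$. Taylor expansion in $t-t_0$ is a ring homomorphism $M\to\Omega[[S]]$.

Because $\mathcal J$ is $\Gamma$-invariant, \eqref{opnorm} holds for every conjugate of the field $M^H$. These fields are stable under $d/dt$, so their elements have expansions that converge for $|S|<1/(pC)$. They generate $M^N$ as a ring. Hence the expansion $W(S)$ of $B(y)$ converges there too. As power series in $z-y_0$, we have
\begin{equation}\label{factor}
B(z)=W(\phi^k(z)-t_0).
\end{equation}

Fix $\rho_1\in|\C_v^\times|$ smaller than $\rho$ and $1/(pC)$. By Corollary \ref{nodiscs}, $t_0$ and $y_0$ are at distance at least $\rho$ from $\C_v$. Let $s_0\le1$ be the distance from $y_0$ to $\C_v$, and let $\omega(s)$ be the Gauss norm of $\phi^k-t_0$ on the disc of radius $s$ about $y_0$. For $s>s_0$ in $|\C_v^\times|$, the value $\omega(s)$ is attained at a point of $\C_v$, so $\omega(s)\ge\rho$. By continuity, $\omega(s)=\rho_1$ for some $s<s_0$.

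The closed disc $D$ of radius $s$ about $y_0$ has no point of $\C_v$. So it contains no pole of $B$ or $\phi^k$, and no critical point of $\phi^k$. Write $\phi^k(z)-t_0=\sum_{i\ge1}a_i(z-y_0)^i$, and let $e$ be the degree of $\phi^k$ on $D$. Then $|a_e|s^e=\rho_1$. Also $|ea_e|s^{e-1}\le|a_1|=\kappa_k$, since the derivative has no zero in $D$. As $|e|\ge1/e$, we get $e\ge\rho_1/\kappa_k$.

By \eqref{factor}, $B$ takes the same value at the $e$ distinct preimages of $t_0$ in $D$. Hence $\deg B\ge e$.
\end{proof}

We will use the following theorem of Levin \cite[Theorem 1]{Le}. Let $J_\C$ and $\mu_\C$ be the complex Julia set and the measure of maximal entropy of $\phi$, and let $D$ be a disc centred on $J_\C$. Suppose that there is an infinite normal family of holomorphic maps $\theta$ on $D$, with no constant limit, such that $\theta^{-1}(J_\C)=J_\C\cap D$ and $\theta^*\mu_\C=\mu_\C$. Then $\phi$ is post-critically finite with parabolic orbifold, that is, $\phi$ is Euclidean.

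\begin{proposition}\label{euclid}
The map $\phi$ is Euclidean.
\end{proposition}

\begin{proof}
By Propositions \ref{unif} and \ref{normal}, the $\Gamma_k$ have normal subgroups of derived length at most $\ell$ whose orbit sizes tend to infinity. We pass freely to subsequences of $k$. Some term of the derived series then has orbit sizes tending to infinity, while the next term has bounded orbits. The two block systems give decompositions
\[
\phi^k=U_k\circ B_k\circ V_k,\qquad \deg V_k=O(1),\qquad n_k=\deg B_k\to\infty.
\]
The monodromy group $\Lambda_k$ of $B_k$ has a regular abelian normal subgroup $A_k$. The fixed set of an element of $\Lambda_k$ is therefore empty or an orbit of its centralizer in $A_k$. In particular a non-trivial element fixes at most $n_k/2$ points.

\emph{Step 1: a subgroup of bounded index in $\Lambda_k$ centralizes a subgroup of bounded index in $A_k$.} Let $g_1,\dots,g_r$ be the non-trivial branch cycles of $B_k$. They generate $\Lambda_k$ and have product $1$. Each has at most $3n_k/4$ cycles, so $r\le7$ by the Riemann--Hurwitz formula. We may assume that $r$ is constant and that the number of cycles of $g_i$, divided by $n_k$, tends to a limit $c_i$. Then $\sum_i(1-c_i)=2$.

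Each $\Lambda_k$ is a quotient of $\Pi=\langle\gamma_1,\dots,\gamma_r\mid\gamma_1\cdots\gamma_r=1\rangle$. By a diagonal argument, we may assume that for each element of $\Pi$ the index of its centralizer in $A_k$ is either bounded or tends to infinity. The elements of the first kind form a normal subgroup $\Pi_0$. Let $e_i\le\infty$ be the order of $\gamma_i$ in $\Pi/\Pi_0$.

For each fixed $j$ with $0<j<e_i$, the element $g_i^j$ fixes $o(n_k)$ points. Hence $c_i\le1/e_i$. If equality holds and $e_i<\infty$, then $g_i^{e_i}$ fixes $n_k-o(n_k)$ points, so it is trivial for large $k$. In particular $\sum_i(1-1/e_i)\le2$. Let $\Delta$ be the quotient of $\Pi$ by the relations $\gamma_i^{e_i}=1$ with $e_i<\infty$.

If $\sum_i(1-1/e_i)<2$, then $\Delta$ is finite. So $\Pi_0$ has finite index in $\Pi$ and is finitely generated. Its image in $\Lambda_k$ has the required property.

If $\sum_i(1-1/e_i)=2$, then $c_i=1/e_i$ for all $i$, and $\Lambda_k$ is a quotient of $\Delta$. Omitting the $e_i$ equal to $1$, the signature is one of
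\[
(\infty,\infty),\ (2,2,\infty),\ (2,2,2,2),\ (3,3,3),\ (2,4,4),\ (2,3,6).
\]
So $\Lambda_k$ has an abelian subgroup of index at most $6$, and this subgroup centralizes its intersection with $A_k$.

\emph{Step 2: symmetries of the Julia set.} By Step 1, a point stabilizer in $\Lambda_k$ has an unbounded number of orbits of bounded size. Equivalently, the curve $B_k(x)=B_k(y)$ has an unbounded number of irreducible components of bounded bidegree. Pull these back by $(V_k,V_k)$. We obtain infinitely many distinct irreducible curves $Q_j(x,y)=0$ of bounded bidegree, each contained in some curve $\phi^k(x)=\phi^k(y)$.

We now work over $\C$. After scaling and passing to a subsequence, $Q_j\to Q\ne0$. The sets over which the first projections are not \'etale have bounded cardinality, so we may assume that they converge to a finite set. Choose $z\in J_\C\cap\C$ outside this set and $w\in\C$ with $Q(z,w)\ne0$.

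On a small disc $D$ about $z$, and for large $j$, the $j$-th curve contains the graph of a holomorphic map $\theta_j\colon D\to\PP^1$ that omits a fixed neighbourhood of $w$. The $\theta_j$ are distinct and form a normal family. Each satisfies $\phi^k\circ\theta_j=\phi^k$ for some $k$, so $\theta_j^{-1}(J_\C)=J_\C\cap D$ and $\theta_j^*\mu_\C=\mu_\C$. The fibres of the $\theta_j$ have bounded size. So $\mu_\C(\theta_j(D'))$ is bounded below for each smaller disc $D'$ about $z$. Since $\mu_\C$ has no atoms, no limit is constant. Levin's theorem applies.
\end{proof}

\section{Solvable points for Euclidean maps}\label{s:end}

It remains to decide which Euclidean maps have solvable branches.

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (2) implies (1).

Assume (3). There are a group $\mathbb G$, either $\mathbb G_m$ or a CM elliptic curve, a non-constant map $\pi\colon\mathbb G\to\PP^1$, and a translate $\psi$ of an isogeny of $\mathbb G$, such that $\pi\circ\psi=\phi\circ\pi$. The image of $\pi$ contains all non-exceptional points. Let $L$ be a number field over which these data, the endomorphisms of $\mathbb G$ and the points of $\pi^{-1}(\alpha)$ are defined. The torsion points of $\mathbb G$ are then defined over $L^{(1)}$.

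Every $\beta\in\phi^{-n}(\alpha)$ is $\pi(Q)$ for some $Q$ with $\psi^n(Q)\in\mathbb G(L)$. The map $\sigma\mapsto\sigma Q-Q$ is a homomorphism from $G_{L^{(1)}}$ to the torsion subgroup. So $Q\in\mathbb G(L^{(2)})$, which proves (2).

Assume (1), and replace $K$ by $L$. The set $\phi^{-\infty}(\alpha)\cap\PP^1(K^{(\ell)})$ is an infinite, locally finite tree rooted at $\alpha$, in which the parent of a point $\beta\ne\alpha$ is $\phi(\beta)$. By K\"onig's lemma it contains a solvable branch $(\beta_n)$. By Proposition \ref{euclid}, $\phi$ is Euclidean.

Suppose that $\phi$ is a Latt\`es map of an elliptic curve $E$ without complex multiplication. Then $\pi\circ\psi=\phi\circ\pi$ as above, and we can take $\pi\colon E\to\PP^1$ of degree $2$ \cite[Theorem 3.1]{Mi}. Enlarge $K$ so that these data and the points of $\pi^{-1}(\alpha)$ are defined over it. A point $Q_n$ above $\beta_n$ is defined over $K^{(\ell+1)}$, and $\psi^n(Q_n)\in E(K)$. So the differences $\sigma Q_n-Q_n$, for $\sigma\in G_K$, are torsion points of $E(K^{(\ell+1)})$. There are at least $[K(\beta_n):K]$ of them. Hence $E(K^{(\ell+1)})$ has infinite torsion.

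By Serre's theorem \cite{Se}, the image of $G_K$ in $\mathrm{GL}_2(\widehat\Z)$ is open. The subsequent terms of its closed derived series are open in $\mathrm{SL}_2(\widehat\Z)$. An open subgroup of $\mathrm{SL}_2(\widehat\Z)$ fixes only finitely many torsion points. This contradiction proves (3).
\end{proof}

\end{document}
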